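# Dimension-Free Black-Box Reductions in Mechanism Design

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a black-box reduction from Bayesian incentive compatible mechanism design to the design of approximation algorithms whose query complexity is polynomial in the dimension of the type space. Each of $n$ agents has arbitrarily correlated values for $d$ alternatives, and the feasibility constraint is any downward-closed one. From a worst-case $\beta$-approximation algorithm and samples of the prior, the reduction builds an exactly Bayesian incentive compatible mechanism with expected welfare at least $\beta\,\mathrm{OPT}-\epsilon$. It makes $\mathrm{poly}(n,d,1/\epsilon)$ queries, where earlier reductions make a number exponential in $d$. The mechanism runs in expected polynomial time after a preprocessing phase. That phase is polynomial except for a single-agent pricing problem, which an NP oracle solves. We also prove that the worst-case guarantee is essential: for an arbitrary algorithm in the same setting, $2^{d^{1/4}}$ queries do not suffice to preserve a constant fraction of its welfare.

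## 1 Introduction

We determine when a Bayesian black-box reduction must pay exponentially for the dimension of the type space, for packing problems in which each agent's alternatives are listed explicitly. Whether this cost can be avoided is the first open question of Dughmi, Hartline, Kleinberg and Niazadeh (2021). The answer depends on the algorithm: *Every worst-case approximation algorithm can be converted into an exactly Bayesian incentive compatible mechanism with the same ratio, up to additive $\epsilon$, using a number of queries polynomial in $1/\epsilon$ and the length of the algorithm's input. For arbitrary algorithms, no polynomial number of queries suffices.*

The mechanism also runs in expected polynomial time once a polynomial amount of data has been precomputed. We do not make the precomputation itself polynomial. It needs an NP oracle, or time exponential in the dimension.

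In our setting each agent receives one of $d$ alternatives or nothing, and her type lists her $d$ values. An alternative might be a route, a slot on a machine, or a bundle from a catalog. For example, an auction in which bidders have arbitrary values for bundles of at most $s$ items is a weighted $(s+1)$-set packing problem. For fixed $s$, local search approximates it within any factor below $2/(s+2)$ (Berman, 2000), and our reduction carries this factor over to a mechanism.

Black-box reductions for Bayesian mechanism design began with the single-dimensional result of Hartline and Lucier (2010). The multi-dimensional reductions of Bei and Huang (2011), Hartline et al. (2015) and Dughmi et al. (2021) replace an agent's type by a surrogate from a list that must cover the type space. For the cube $[0,1]^d$ that list has length $\epsilon^{-\Omega(d)}$. The reductions of Cai et al. (2012, 2013, 2021) accept approximation algorithms, but they keep variables for every type and so are exponential in $d$ as well. Gergatsouli et al. (2019) showed that such a cost is unavoidable for arbitrary algorithms and an additive buyer. The reductions of Lavi and Swamy (2011) and Dughmi and Roughgarden (2014) are polynomial in the dimension, and even give dominant strategies. They require, respectively, a guarantee against a tractable linear relaxation and a fully polynomial approximation scheme. We require only an approximation ratio.

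**Implementing Menus from Samples.** An agent who chooses from a randomly drawn price menu has no reason to lie. So it suffices to make each agent's interim allocation equal her average choice from a list of menus. Equality must be exact, and it must hold for every type, including types that are never sampled. Yet learning from samples can only give an allocation rule that delivers the menu choices on average over types.

Our first result closes this gap. A type that is short of service is detected by a fresh test and given priority. All menus are then scaled by a common factor, which is close to one if shortages are rare and close to zero if they are not. We never compute this factor. We only flip a coin with that bias, and a Bernoulli factory discards exactly the excess service. The rare uniform branch that gives the factory its slack follows Hartline and Lucier (2010). Factories are used to hit prescribed interim probabilities by Bhawalkar et al. (2024).

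**Black-box Reductions in Mechanism Design.** Our second result finds the menus. From one agent's point of view, the optimal but intractable VCG mechanism is a random menu of $d$ prices. Good menus can therefore be learned from $\mathrm{poly}(d)$ samples, however large the type space is. To make the algorithm deliver what the menus promise, we attach a vector of weights to every type and raise a weight when its alternative is under-delivered.

Per-type weights and single-agent subproblems appear in Cai et al. (2012), Alaei et al. (2012) and Bhalgat et al. (2013). Realizing a scaled fractional solution with an approximation algorithm is the idea of Carr and Vempala (2002) and Lavi and Swamy (2011). The new point is that the weights need not be stored or generalized from one type to another. The weights of any type can be regenerated on demand by replaying a short record of the preprocessing. The same method approximates the revenue of the best deterministic dominant-strategy mechanism.

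**Organization.** Section 2 collects the Bernoulli factories we use. Section 3 defines the model and shows how to implement menus exactly. Section 4 studies the single-agent pricing problem. Section 5 gives the reduction, and Section 6 proves the lower bound for arbitrary algorithms.

## 2 Basics of Bernoulli Factories

A *$p$-coin* is a source of independent bits with mean $p$. A Bernoulli factory simulates a new coin exactly from coins of unknown bias. Complements, products and averages of biases take at most one flip of each input coin. We use two further constructions.

1. *Doubling* (Huber, 2016). If $2p\le 1-\mu$ for a known $\mu>0$, a $2p$-coin can be simulated with at most $19/\mu$ flips of a $p$-coin in expectation.
2. *Bernoulli Race* (Dughmi et al., 2021). Given a $p_1$-coin and a $p_2$-coin, repeatedly flip a uniformly chosen one until heads appears. The first coin wins with probability $p_1/(p_1+p_2)$, and the expected number of flips is $2/(p_1+p_2)$.

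Together they give a quantitative form of the division factory of Nacu and Peres (2005).

**Lemma 2.1.** *Given an $r$-coin and a $q$-coin with $q\ge r+\mu$ for a known $\mu>0$, an $(r/q)$-coin can be simulated with at most $38/\mu^2$ flips in expectation.*

*Proof.* Average the $(1-q)$-coin and the $r$-coin, and double the result. This gives a coin of bias $1-(q-r)\le1-\mu$, whose complement has bias $q-r$. Race the $r$-coin against this complement. The $r$-coin wins with probability $r/q$. The race takes $2/q\le 2/\mu$ steps in expectation, each of expected cost at most $19/\mu$. ∎

## 3 Implementing Menus from Samples

### 3.1 Problem Definition and Notations

There are $n$ risk-neutral agents with quasi-linear utility. Agent $i$ has a type $v_i\in[0,1]^d$ drawn from $D_i$, independently of the other agents. We write $D=D_1\times\dots\times D_n$. Nothing is assumed about the dependence among the coordinates of $v_i$.

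An outcome is $x=(x_1,\dots,x_n)$. Here $x_i$ is the unit vector $e_j$ if agent $i$ receives alternative $j$, and $x_i=e_0=0$ if she receives nothing. Her value is $v_i\cdot x_i$. The set $\mathcal F$ of feasible outcomes is *downward closed*: replacing any $x_i$ by $0$ preserves feasibility. A *singleton* is an outcome that serves at most one agent. All singletons are feasible, since an alternative that is infeasible on its own can be deleted.

For weights $w\in\mathbb R_+^{nd}$, let $\mathrm{OPT}(w)=\max_{x\in\mathcal F}w\cdot x$, and let $\mathrm{OPT}=\mathbf E_{v\sim D}[\mathrm{OPT}(v)]$. A possibly randomized algorithm $\mathcal A$ with outputs in $\mathcal F$ is a *$\beta$-approximation* if
$$\mathbf E[w\cdot\mathcal A(w)]\ \ge\ \beta\,\mathrm{OPT}(w)\qquad\text{for all } w\in\mathbb R_+^{nd}.$$

A reduction does not know $\mathcal F$. A *query* is a call to $\mathcal A$, which uses fresh private coins, or a draw of a profile from $D$. The reduction may output a singleton, or an answer of $\mathcal A$ from which it has removed some agents. Apart from the singletons, this is the model of Gergatsouli et al. (2019) and Banihashem et al. (2026). Arithmetic operations and draws of known bias have unit cost, and all maps are taken to be measurable.

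An agent's *interim* allocation and payment at a report are her expected allocation and payment when the others report types drawn from $D_{-i}$. A mechanism is *Bayesian incentive compatible* (BIC) if the true report maximizes interim utility for every agent and every type in $[0,1]^d$. It is *ex post individually rational* if a truthful agent never pays more than her value for what she receives.

**Definition 3.1.** A *menu* $P$ consists of prices $p\in[0,2]^d$ and a strict order on $\{0,1,\dots,d\}$. Put $v_0=p_0=0$. Type $v$ *chooses* the first $j$ in the order that maximizes $v_j-p_j$. We write $\chi(v,P)=e_j$ for her choice and $\pi(v,P)=p_j$ for its price.

An alternative priced above $1$ is never chosen. The *empty menu* prices every alternative at $2$.

**Definition 3.2.** A *plan* consists of menus $P_i^1,\dots,P_i^T$ for each agent $i$, and a randomized *raw rule* $R$ from type profiles to $\mathcal F$. The *target* and the *supply* of type $v$ of agent $i$ are
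$$y_i(v)=\frac1T\sum_{t=1}^T\chi(v,P_i^t),\qquad a_i(v)=\mathbf E_{v_{-i}\sim D_{-i}}\big[R_i(v,v_{-i})\big].$$
The *value* and the *deficit* of the plan are
$$Y=\sum_i\mathbf E_{v\sim D_i}[v\cdot y_i(v)],\qquad \Delta=\sum_i\mathbf E_{v\sim D_i}\big\|(y_i(v)-a_i(v))_+\big\|_1 .$$

The raw rule need have no incentive properties. A small deficit also leaves room for individual types to get none of their target.

### 3.2 Exact Implementation

Fix a plan and $\epsilon\in(0,1/2]$. Set
$$\mu=\frac{\epsilon}{2nd},\qquad \gamma=\frac\mu8,\qquad K=\Big\lceil\frac2\mu\ln\frac1\mu\Big\rceil,\qquad \tau=\frac\gamma K .$$

To *test* agent $i$ at report $v$, run $R(v,v_{-i})$ on $\lceil\ln(2d/\tau)/(2\gamma^2)\rceil$ fresh draws of $v_{-i}$. Let $\hat a$ be her average allocation in these runs. *Flag* her if $y_{ij}(v)-\hat a_j>2\gamma$ for some $j$. The test does not look at the other agents' reports. Hoeffding's inequality gives two facts for every $v$.

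* **(T1)** If $y_{ij}(v)-a_{ij}(v)>3\gamma$ for some $j$, she is flagged with probability at least $1-\tau$.
* **(T2)** If $y_{ij}(v)-a_{ij}(v)\le\gamma$ for all $j$, she is flagged with probability at most $\tau$.

> **Algorithm 1: The Priority Rule**
>
> 1. With probability $\epsilon$, pick a uniform pair $(i,j)\in[n]\times[d]$, give alternative $j$ to agent $i$ alone, and stop.
> 2. Test every agent at her report.
> 3. If nobody is flagged, output a fresh run of $R$ on the reports.
> 4. Otherwise, let $i$ be the first flagged agent. Draw a uniform $t\in[T]$ and give $\chi(v_i,P_i^t)$ to agent $i$ alone.

Let $q_{ij}(v)$ be the interim probability that Algorithm 1 gives alternative $j$ to agent $i$ at report $v$. Let $\varphi$ be the probability that some agent is flagged when a profile drawn from $D$ is tested. Define
$$g=(1-\epsilon)(1-\varphi)^K .$$
The number $g$ depends only on the plan, the prior and $\epsilon$.

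We cannot compute $q_{ij}(v)$ or $g$, but we have coins for both. For a $q_{ij}(v)$-coin, run Algorithm 1 on $v$ and a fresh $v_{-i}$. For a $g$-coin, flip a $(1-\epsilon)$-coin, test $K$ fresh profiles, and report heads if the coin shows heads and nobody is flagged. Since $y_{ij}(v)$ is known, we also have a coin of bias $g\,y_{ij}(v)$.

> **Algorithm 2: The Menu Mechanism**
>
> 1. Run Algorithm 1 on the reports.
> 2. For each agent $i$ who was given an alternative $j\neq0$, flip a coin of bias $g\,y_{ij}(v_i)/q_{ij}(v_i)$, using Lemma 2.1 and fresh randomness. On tails, take the alternative away.
> 3. If agent $i$ keeps $j$, charge her the average of $\pi(v_i,P_i^t)$ over those $t$ with $\chi(v_i,P_i^t)=e_j$. Otherwise charge nothing.

**Theorem 3.3.** *For every plan, Algorithm 2 is BIC and ex post individually rational, and its payments are nonnegative. The interim allocation of agent $i$ at every report $v$ is exactly $g\,y_i(v)$, and*
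$$g\ \ge\ 1-2\epsilon-(K/\gamma)\,\Delta .$$
*On every report profile it uses, in expectation, $\mathrm{poly}(n,d,1/\epsilon)$ samples and runs of $R$, and $\mathrm{poly}(n,d,T,1/\epsilon)$ further operations.*

The proof rests on the following lemma, which assumes nothing about the deficit.

**Lemma 3.4.** *For all $i\in[n]$, $j\in[d]$ and $v\in[0,1]^d$, we have $q_{ij}(v)\ge g\,y_{ij}(v)+\mu$.*

*Proof.* Write $q,y,a$ for $q_{ij}(v),y_{ij}(v),a_{ij}(v)$. Step 1 of Algorithm 1 contributes $\epsilon/(nd)=2\mu$ to $q$. If $\varphi>\mu/2$, then $g\le e^{-K\mu/2}\le\mu$, and this contribution already proves the claim.

Suppose then that $\varphi\le\mu/2$. Let $f$ be the probability that agent $i$ is flagged at $v$. If Steps 2–4 ignored the flags of the other agents, they would give her $j$ with probability
$$fy+(1-f)a=y-(1-f)(y-a).$$
This is at least $y-3\gamma$, because either $y-a\le3\gamma$, or (T1) gives $1-f\le\tau\le\gamma$. Ignoring the other flags changes the outcome only if another agent is flagged, which has probability at most $\varphi$. Hence
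$$q\ \ge\ 2\mu+(1-\epsilon)(y-3\gamma-\varphi)\ \ge\ (1-\epsilon)y+2\mu-\tfrac38\mu-\tfrac12\mu\ \ge\ gy+\mu. \qquad∎$$

*Proof of Theorem 3.3.* By Lemma 3.4, the division in Step 2 meets the hypothesis of Lemma 2.1. This gives the complexity bounds. Agent $i$ with report $v'$ keeps $j$ with interim probability
$$q_{ij}(v')\cdot\frac{g\,y_{ij}(v')}{q_{ij}(v')}=g\,y_{ij}(v').$$
Her interim payment is therefore $(g/T)\sum_t\pi(v',P_i^t)$. If her true type is $v$, her interim utility is
$$\frac gT\sum_{t=1}^T\big(v\cdot\chi(v',P_i^t)-\pi(v',P_i^t)\big).$$
The report $v'=v$ maximizes every term, so the mechanism is BIC. A truthful agent who keeps $j$ pays an average of prices at which she chose $j$, and each such price lies in $[0,v_j]$.

Finally, (T2) and Markov's inequality give $\varphi\le n\tau+\Delta/\gamma$. Since $Kn\tau=n\gamma\le\epsilon$, we obtain $g\ge1-\epsilon-K\varphi\ge1-2\epsilon-(K/\gamma)\Delta$. ∎

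## 4 The Single-Agent Pricing Problem

It remains to find a plan with high value and low deficit. Its menus will be solutions to the following problem, in which $w_j$ acts as the cost of supplying alternative $j$ to a buyer.

**Definition 4.1.** The *pricing problem* takes $N$ pairs $(v^s,w^s)\in[0,1]^d\times[0,B]^d$, where $B\ge1$. It asks for a menu $P$ that maximizes $\sum_s(v^s-w^s)\cdot\chi(v^s,P)$.

The problem involves neither $\mathcal A$ nor $\mathcal F$. For a fixed order, the prices that induce a given list of choices are the solutions of a system of strict and weak linear inequalities. So for rational inputs some optimal menu has polynomial bit length, and it can be found in polynomial time with an NP oracle. Exhaustive search over the patterns counted in Lemma 4.3 also works and makes no queries.

We need two facts about menus. The first is the taxation principle for VCG, with attention to ties.

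**Lemma 4.2.** *There is a rule $x^*$ from profiles to $\mathcal F$ with $v\cdot x^*(v)=\mathrm{OPT}(v)$, and there are menus $P_i^*(v_{-i})$, such that $x_i^*(v)=\chi(v_i,P_i^*(v_{-i}))$ for all $i$ and $v$.*

*Proof.* Order $\mathcal F$ arbitrarily, and let $x^*(v)$ be the first optimal outcome. Fix $i$ and $v_{-i}$. For $j\in\{0,\dots,d\}$, let $W_j$ be the largest value the other agents obtain in a feasible outcome with $x_i=e_j$. Let $o^j$ be the first such outcome that attains $W_j$. Downward closure gives $W_j\le W_0$.

The outcome $x^*(v)$ is the first of the outcomes $o^j$ whose index maximizes $v_{ij}-(W_0-W_j)$. So take $p_j=\min\{2,W_0-W_j\}$, and order the indices as the outcomes $o^j$ are ordered. The cap affects only alternatives that are never chosen. ∎

The second fact is that pricing generalizes from polynomially many samples.

**Lemma 4.3.** *Let $(v,w)$ have any distribution on $[0,1]^d\times[0,B]^d$, and put $G(P)=\mathbf E[(v-w)\cdot\chi(v,P)]$. Let $\hat P$ solve the pricing problem on $N\ge d$ independent draws. Then*
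$$\mathbf E[G(\hat P)]\ \ge\ \sup_PG(P)-\rho,\qquad\text{where }\ \rho=5Bd\sqrt{\ln(2N+1)/N}.$$

*Proof.* The choices of the $N$ sampled types are determined by the order and by the signs of $(v^s_j-v^s_k)-(p_j-p_k)$. For each pair $\{j,k\}\subseteq\{0,\dots,d\}$, these signs depend only on the position of $p_j-p_k$ among $N$ given numbers. The number of patterns of choices is therefore at most
$$\Pi=(d+1)!\,(2N+1)^{d(d+1)/2},$$
and $\ln\Pi\le3d^2\ln(2N+1)$.

Let $\hat G$ be the empirical version of $G$. Each of its terms has absolute value at most $B$. Symmetrization and Massart's lemma (Shalev-Shwartz and Ben-David, 2014, Lemmas 26.2 and 26.8) give
$$\mathbf E\sup_P\big(\hat G(P)-G(P)\big)\ \le\ 2B\sqrt{2\ln\Pi/N}\ \le\ \rho .$$
So for each fixed $P$ we have $\mathbf E[G(\hat P)]\ge\mathbf E[\hat G(\hat P)]-\rho\ge\mathbf E[\hat G(P)]-\rho=G(P)-\rho$. ∎

## 5 A Dimension-Free Black-box Reduction

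### 5.1 Weights by Replay

Fix $B\ge1$ and $\delta\in(0,1)$. Set
$$k=\lceil5nB/\delta\rceil,\qquad T=dk^2,\qquad \eta=B/k .$$
Let $N\ge d$ be the smallest integer for which the error $\rho$ of Lemma 4.3 is at most $\delta/(2n)$.

The preprocessing has $T$ rounds. Round $t$ records a menu $P_i^t$ for each agent and one profile of weights $z^t\in[0,B]^{nd}$. Let $\mathcal H_t$ be the record of rounds $1,\dots,t-1$. The next procedure uses $\mathcal H_t$ to assign weights to any type, whether or not that type has been seen before.

> **Algorithm 3: $\mathrm{Replay}(i,v,t)$**
>
> 1. Set $w\leftarrow0\in\mathbb R^d$.
> 2. For $s=1,\dots,t-1$:
>    * Call $\mathcal A(w,z^s_{-i})$, and let $b$ be the allocation of agent $i$.
>    * Set $w\leftarrow w+\eta\,(\chi(v,P_i^s)-b)$, and clip each coordinate to $[0,B]$.
> 3. Return $w$.

> **Algorithm 4: Learning a Plan**
>
> For $t=1,\dots,T$:
>
> 1. For each agent $i$, draw $N$ types from $D_i$ and pair each type $v$ with $\mathrm{Replay}(i,v,t)$. Record as $P_i^t$ a solution of the pricing problem on these pairs.
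> 2. Draw a fresh profile $u\sim D$. Record $z^t$, where $z_i^t=\mathrm{Replay}(i,u_i,t)$.
>
> The plan consists of the recorded menus and the following raw rule $R$. On a profile $v$, draw a uniform $t\in[T]$, set $w_i=\mathrm{Replay}(i,v_i,t)$ for each $i$, and output $\mathcal A(w)$.

A replay makes fewer than $T$ calls to $\mathcal A$. It does not replay the other agents, whose weights it reads from the record. Thus the preprocessing makes at most $n(N+1)T^2$ calls, and a run of $R$ makes at most $nT+1$.

### 5.2 Value and Deficit of the Plan

**Theorem 5.1.** *If $\mathcal A$ is a $\beta$-approximation, the plan produced by Algorithm 4 satisfies*
$$\mathbf E[\,Y-B\Delta\,]\ \ge\ \beta\,\mathrm{OPT}-\delta .$$

*Proof overview.* We follow a fresh profile of types through the preprocessing.

* *Step I.* The menus earn at least $\beta$ times what VCG earns, when weights are counted as costs.
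* *Step II.* The algorithm collects at least $\beta$ times the weight that VCG collects. The weight of VCG then cancels between the two bounds.
* *Step III.* For each type, the remaining weight terms are at most $-B$ times its observed shortfall, up to a small regret.
* *Step IV.* The observed shortfall bounds the deficit.

*Proof details.* Draw a profile $v\sim D$ independently of the preprocessing. For each $i$, run one replay of $v_i$ through all $T$ rounds, with its own coins and with no effect on the record. Let $w_i^t$ be its weight vector at the start of round $t$. Let $b_i^t$ be the allocation it observes in that round, and let $\chi_i^t=\chi(v_i,P_i^t)$. Conditioned on $\mathcal H_t$, the following hold.

* The pairs $(v_i,w_i^t)$ are independent across agents, and each has the law of the pairs used to compute $P_i^t$.
* The profile $w^t$ has the law of $z^t$.
* The menus $P_i^t$ and the profile $z^t$ are independent of $(v,w^t)$.

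Let $x^*$ be the rule of Lemma 4.2.

**Step I: the menus.** Condition on $\mathcal H_t$, and let $G$ be the function of Lemma 4.3 for the pair $(v_i,w_i^t)$. The menu $P_i^*(v_{-i})$ is independent of this pair, so
$$\mathbf E\big[(v_i-w_i^t)\cdot x_i^*(v)\mid\mathcal H_t\big]\ \le\ \sup_PG(P).$$
The empty menu shows that $\sup_PG(P)\ge0$, and hence $\sup_PG(P)\ge\beta\sup_PG(P)$. Lemma 4.3 now gives
$$\mathbf E\big[(v_i-w_i^t)\cdot\chi_i^t\big]\ \ge\ \beta\,\mathbf E\big[(v_i-w_i^t)\cdot x_i^*(v)\big]-\frac{\delta}{2n}.\tag{1}$$

**Step II: the algorithm.** Given $\mathcal H_t$, the input $(w_i^t,z_{-i}^t)$ that produces $b_i^t$ has the same law as $w^t$. Since $x^*(v)$ is feasible,
$$\sum_i\mathbf E[w_i^t\cdot b_i^t]\ =\ \mathbf E[w^t\cdot\mathcal A(w^t)]\ \ge\ \beta\,\mathbf E[w^t\cdot x^*(v)].\tag{2}$$
Add (2) to the sum of (1) over agents, and average over rounds. The terms $w^t\cdot x^*(v)$ cancel, leaving
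$$\mathbf E[Y]+\sum_i\mathbf E\Big[\frac1T\sum_tw_i^t\cdot(b_i^t-\chi_i^t)\Big]\ \ge\ \beta\,\mathrm{OPT}-\frac\delta2.\tag{3}$$

**Step III: the regret of one type.** The replay is online gradient descent (Zinkevich, 2003), and we repeat its short analysis. Fix $i$ and any $c\in[0,B]^d$. Clipping does not increase the distance to $c$, and $\|b_i^t-\chi_i^t\|_2^2\le2$. Therefore
$$\|w_i^{t+1}-c\|_2^2\ \le\ \|w_i^t-c\|_2^2-2\eta\,(w_i^t-c)\cdot(b_i^t-\chi_i^t)+2\eta^2 .$$
Summing over $t$ gives
$$\frac1T\sum_t(w_i^t-c)\cdot(b_i^t-\chi_i^t)\ \le\ \frac{dB^2}{2\eta T}+\eta\ =\ \frac{3B}{2k}.$$
This holds in every realization and for every $c$. Let $\bar b_i=\frac1T\sum_tb_i^t$. Choose $c_j=B$ where $y_{ij}(v_i)>\bar b_{ij}$, and $c_j=0$ elsewhere. Then
$$\frac1T\sum_tw_i^t\cdot(b_i^t-\chi_i^t)\ \le\ -B\,\big\|(y_i(v_i)-\bar b_i)_+\big\|_1+\frac{3B}{2k}.\tag{4}$$

**Step IV: from observed shortfall to deficit.** For a fixed vector $w$, define
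$$F_i^t(w)=\mathbf E[\mathcal A_i(w,z_{-i}^t)\mid\mathcal H_t].$$
Put $m_i^t=F_i^t(w_i^t)$ and $\bar m_i=\frac1T\sum_tm_i^t$. Then $m_i^t$ is the expectation of $b_i^t$ given $v_i$, the record $\mathcal H_t$, and the earlier rounds of this replay. So the vectors $b_i^t-m_i^t$ are martingale differences, each with expected squared norm at most $1$. It follows that
$$\mathbf E\|\bar b_i-\bar m_i\|_1\ \le\ \sqrt{d\;\mathbf E\|\bar b_i-\bar m_i\|_2^2}\ \le\ \sqrt{d/T}\ =\ 1/k .$$

Now condition on $v_i$ and the whole record. The vector $w_i^t$ then has the law of $\mathrm{Replay}(i,v_i,t)$. When the raw rule draws round $t$ and the other types come from $D_{-i}$, their weights have the law that $z^t_{-i}$ has given $\mathcal H_t$. Hence the conditional expectation of $\bar m_i$ is exactly the supply $a_i(v_i)$. The target $y_i(v_i)$ is fixed by the conditioning, so Jensen's inequality gives
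$$\mathbf E\big\|(y_i(v_i)-a_i(v_i))_+\big\|_1\ \le\ \mathbf E\big\|(y_i(v_i)-\bar m_i)_+\big\|_1\ \le\ \mathbf E\big\|(y_i(v_i)-\bar b_i)_+\big\|_1+\frac1k.\tag{5}$$

Combining (3), (4) and (5),
$$\mathbf E[Y-B\Delta]\ \ge\ \beta\,\mathrm{OPT}-\frac\delta2-\frac{5nB}{2k}\ \ge\ \beta\,\mathrm{OPT}-\delta. \qquad∎$$

**Remark.** Step I uses only a $\beta$ fraction of the optimal pricing objective. So the theorem holds unchanged if the pricing solver is itself only a $\beta$-approximation. The two approximation factors do not multiply.

### 5.3 The End-to-End Reduction

**Theorem 5.2 (Dimension-free reduction).** *Let $\mathcal A$ be a $\beta$-approximation for a downward-closed problem, and let $\epsilon\in(0,1)$. There is a reduction, consisting of a preprocessing phase and a mechanism, with the following properties.*

1. *For every result of the preprocessing, the mechanism is exactly BIC and ex post individually rational, and its payments are nonnegative.*
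2. *Its expected welfare, over the preprocessing, the types and its own coins, is at least $\beta\,\mathrm{OPT}-\epsilon$.*
3. *The preprocessing uses $\mathrm{poly}(n,d,1/\epsilon)$ queries, operations and calls to a pricing solver.*
4. *On every report profile, the mechanism uses $\mathrm{poly}(n,d,1/\epsilon)$ queries and operations in expectation. It does not call the solver.*

*Proof.* Use Algorithm 2 with parameter $\epsilon'=\epsilon/(4n)$, and let $K$ and $\gamma$ be its constants. Give it the plan from Algorithm 4 with $B=\lceil nK/\gamma\rceil$ and $\delta=\epsilon/2$. All parameters are polynomial in $n$, $d$ and $1/\epsilon$. Parts 1, 3 and 4 follow from Theorem 3.3 and the counts in Section 5.1.

Given the plan, the expected welfare is $gY$. Since $Y\le n$ and $g\le1$, Theorem 3.3 gives
$$gY\ \ge\ Y-n(1-g)\ \ge\ Y-B\Delta-\epsilon/2 .$$
Taking expectations and applying Theorem 5.1 proves part 2. ∎

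The reduction does not need to know $\beta$. Part 1 holds even if $\mathcal A$ has no guarantee and the pricing solver returns arbitrary menus. Fixing a record whose welfare is at least the average gives the following equivalence between algorithms and mechanisms with advice.

**Corollary 5.3.** *Suppose a downward-closed problem has a polynomial-time $\beta$-approximation, and its prior can be sampled in polynomial time. Then it has an exactly BIC mechanism with expected welfare at least $\beta\,\mathrm{OPT}-\epsilon$ that runs in expected time $\mathrm{poly}(n,d,1/\epsilon)$, given advice of size $\mathrm{poly}(n,d,1/\epsilon)$.*

### 5.4 Revenue

Steps I and II used VCG only as a feasible rule that offers menus. Call a rule $x^*$ from profiles to $\mathcal F$ *menu-based* if there are menus $P_i^*(v_{-i})$ with $x_i^*(v)=\chi(v_i,P_i^*(v_{-i}))$ almost surely, and it charges the prices of these choices. Let $\mathrm{REV}$ be the supremum of the expected revenue of such rules.

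By the taxation principle, every deterministic, dominant-strategy truthful, individually rational mechanism with nonnegative payments is menu-based up to ties. Ties have probability zero when the priors have densities. Some restriction on the benchmark is needed, because learning a near-optimal lottery mechanism takes exponentially many samples even for one unit-demand buyer (Dughmi et al., 2014).

**Theorem 5.4.** *Theorem 5.2 holds with part 2 replaced by expected revenue at least $\beta\,\mathrm{REV}-\epsilon$, where the pricing problem counts rounded prices in place of values.*

*Proof.* Let $\kappa=1/\lceil2n/\epsilon\rceil$ and $\sigma(v,P)=\kappa\lfloor\pi(v,P)/\kappa\rfloor\in[0,1]$. Replace $v\cdot\chi(v,P)$ by $\sigma(v,P)$ in the pricing problem and in the definition of $Y$. The terms of the pricing objective are now determined by the choices and the $d$ rounded prices. So the count $\Pi$ in Lemma 4.3 grows by a factor of at most $(1/\kappa+1)^d$, and a polynomial $N$ still suffices.

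Run the proof of Theorem 5.1 with any menu-based rule as $x^*$. Rounding lowers its revenue by at most $n\kappa\le\epsilon/2$, so $\mathbf E[Y-B\Delta]\ge\beta\,\mathrm{REV}-\epsilon/2-\delta$. The interim payments computed in the proof of Theorem 3.3 show that Algorithm 2 earns at least $gY$. Conclude as in Theorem 5.2, with $\epsilon/2$ in place of $\epsilon$. ∎

## 6 A Lower Bound for Arbitrary Algorithms

The reduction of Dughmi et al. (2021) preserves the expected welfare of any algorithm, with or without a guarantee. We show that this stronger goal requires a superpolynomial dependence on $d$ in the model of Section 3.1. The lower bound of Gergatsouli et al. (2019) does not apply directly, since their buyer can receive exponentially many different bundles. Like theirs, our argument hides a profitable misreport from the reduction. It uses the fact that the prior is available only through samples.

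**Theorem 6.1.** *Let $d$ be sufficiently large and $n=d$. Suppose a reduction is BIC for every algorithm and prior. Suppose also that under truthful reports it makes at most $2^{d^{1/4}}$ queries in expectation, preprocessing included. Then there is an instance on which the algorithm has expected welfare $d/4$ and the reduction has expected welfare $O(d^{3/4})$.*

*Proof.* Set
$$h=\lfloor\sqrt d\rfloor,\qquad L=\lceil d^{1/4}\rceil,\qquad Q=\lceil d\,2^{d^{1/4}}\rceil,\qquad M=d^2Q .$$

**The instance.** For each agent $i$ and each $m\in[M]$, independently draw a uniform set $U_{im}\subseteq[d]$ of size $2h$, and a uniform subset $S_{im}\subseteq U_{im}$ of size $h$. A draw from $D_i$ picks a uniform index $m$. With equal probability it then returns the *high* type $\mathbf 1_{U_{im}}$ or its *low* partner $\frac12\mathbf 1_{S_{im}}$.

The algorithm treats the agents independently. If agent $i$'s input is one of her low types, she gets a uniformly random element of its support. Otherwise she gets nothing. Let $\mathcal F$ be the downward closure of these outputs and the singletons. The algorithm's expected welfare is $d/4$.

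**Low types do no better than high types.** Fix the instance. Let $v^H$ and $v^L$ be partner types of one agent, with interim allocations $x^H$ and $x^L$. Adding their two incentive constraints gives $(v^H-v^L)\cdot(x^H-x^L)\ge0$. Since $v^L\le v^H-v^L\le v^H$ coordinatewise,
$$v^H\cdot x^H\ \ge\ (v^H-v^L)\cdot x^H\ \ge\ (v^H-v^L)\cdot x^L\ \ge\ v^L\cdot x^L .$$
So the reduction's expected welfare is at most twice the expected welfare of the agents with high types.

**High types are rarely served.** Now draw the instance, the true profile and all coins at random. For each high agent $i$, let $m_i$ be her index, and write $U_i=U_{im_i}$ and $S_i=S_{im_i}$.

Couple the real execution with an altered one. In the altered execution, the algorithm omits index $m_i$ from the list of low types of each high agent $i$. The altered execution stops after $Q$ queries, or just before receiving a sample that uses index $m_i$ for a high agent $i$. Given everything except the sets $S_i$, it is independent of these sets. Each of the following five events has probability at most $1/d$ when $d$ is large.

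1. *The real execution makes more than $Q$ queries.* This is Markov's inequality.
2. *The altered execution is stopped by a sample.* The probability is at most $Qd/M=1/d$.
3. *The altered execution submits $\frac12\mathbf 1_{S_i}$ for some high agent $i$.* Each $S_i$ is uniform among $\binom{2h}{h}\ge2^h$ sets and is independent of that execution. The probability is at most $Qd\,2^{-h}$.
4. *Some high agent $i$ has $|S_{im}\cap U_i|\ge L$ for some $m\ne m_i$.* For one pair $(i,m)$ the probability is at most $\binom{2h}{L}(h/d)^L\le2^L/L!$. There are at most $dM=2^{L+O(\log d)}$ pairs, while $L!=2^{\Omega(L\log d)}$.
5. *Event 4 fails, but some answer in the altered execution gives at least $6dL/h$ high agents an element of their own set $U_i$.* When event 4 fails, each call does this for each high agent independently with probability at most $L/h$, given the past. A Chernoff bound and a union bound over the calls give probability at most $Q\,2^{-6dL/h}$.

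If none of these events occurs, the two executions coincide. The reduction outputs a singleton or part of an answer, so the high agents obtain total value at most $6dL/h$. In every case they obtain at most $d$. Their expected welfare is therefore at most $6dL/h+5=O(d^{3/4})$. Some fixed instance does no better than this average, which completes the proof. ∎

## 7 Summary and Future Directions

For downward-closed problems with explicitly listed alternatives, a worst-case approximation guarantee removes the exponential cost of dimension from Bayesian black-box reductions. With the guarantee, polynomially many queries give an exactly BIC mechanism with the same ratio, and the mechanism is fast once its record has been computed. Without the guarantee, the cost is superpolynomial.

The result has three limitations, each of which suggests a question.

* *Preprocessing time.* We solve the pricing problem with an NP oracle or by exhaustive search. Can the entire reduction run in polynomial time, or is there a computational obstruction? By Theorem 5.2, no query lower bound can provide one.
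* *Succinct outcome spaces.* Our bounds are polynomial in the number of alternatives per agent. When agents receive arbitrary bundles, VCG menus no longer have few parameters. Which classes of short menus come close to optimal welfare there?
* *Dominant strategies.* Our menus do not depend on the other agents' reports, and they are honored only in expectation over those reports. For arbitrary algorithms, reductions to dominant-strategy truthfulness face lower bounds even with single-parameter agents (Chawla et al., 2012; Banihashem et al., 2026). We do not know whether a worst-case guarantee and downward closure make Theorem 5.2 true with dominant strategies.

## References

S. Alaei, H. Fu, N. Haghpanah, J. Hartline and A. Malekian. Bayesian optimal auctions via multi- to single-agent reduction. *EC*, 2012.

K. Banihashem, M. T. Hajiaghayi and B. Lucier. Query lower bounds for black-box dominant-strategy truthful reductions. arXiv:2612.35189, 2026.

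X. Bei and Z. Huang. Bayesian incentive compatibility via fractional assignments. *SODA*, 2011.

P. Berman. A $d/2$ approximation for maximum weight independent set in $d$-claw free graphs. *SWAT*, 2000.

A. Bhalgat, S. Gollapudi and K. Munagala. Optimal auctions via the multiplicative weight method. *EC*, 2013.

K. Bhawalkar, M. Mertzanidis, D. Mohan and A. Psomas. Mechanism design via the interim relaxation. arXiv:2407.12699, 2024.

Y. Cai, C. Daskalakis and S. M. Weinberg. Optimal multi-dimensional mechanism design: Reducing revenue to welfare maximization. *FOCS*, 2012.

Y. Cai, C. Daskalakis and S. M. Weinberg. Reducing revenue to welfare maximization: Approximation algorithms and other generalizations. *SODA*, 2013.

Y. Cai, A. Oikonomou, G. Velegkas and M. Zhao. An efficient $\varepsilon$-BIC to BIC transformation and its application to black-box reduction in revenue maximization. *SODA*, 2021.

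R. Carr and S. Vempala. Randomized metarounding. *Random Structures & Algorithms* 20(3), 2002.

S. Chawla, N. Immorlica and B. Lucier. On the limits of black-box reductions in mechanism design. *STOC*, 2012.

S. Dughmi, L. Han and N. Nisan. Sampling and representation complexity of revenue maximization. *WINE*, 2014.

S. Dughmi, J. Hartline, R. Kleinberg and R. Niazadeh. Bernoulli factories and black-box reductions in mechanism design. *Journal of the ACM* 68(2), 2021.

S. Dughmi and T. Roughgarden. Black-box randomized reductions in algorithmic mechanism design. *SIAM Journal on Computing* 43(1), 2014.

E. Gergatsouli, B. Lucier and C. Tzamos. The complexity of black-box mechanism design with priors. *EC*, 2019.

J. Hartline, R. Kleinberg and A. Malekian. Bayesian incentive compatibility via matchings. *Games and Economic Behavior* 92, 2015.

J. Hartline and B. Lucier. Bayesian algorithmic mechanism design. *STOC*, 2010.

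M. Huber. Nearly optimal Bernoulli factories for linear functions. *Combinatorics, Probability and Computing* 25(4), 2016.

R. Lavi and C. Swamy. Truthful and near-optimal mechanism design via linear programming. *Journal of the ACM* 58(6), 2011.

Ş. Nacu and Y. Peres. Fast simulation of new coins from old. *Annals of Applied Probability* 15(1A), 2005.

S. Shalev-Shwartz and S. Ben-David. *Understanding Machine Learning*. Cambridge University Press, 2014.

M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. *ICML*, 2003.
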